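\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Rn}{{{\mathbb R}^n}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Higher Neumann eigenvalues --- the ball in high dimensions]{The ball maximizes higher Neumann eigenvalues in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ball is shown to maximize the $(n+1)$-st positive Neumann eigenvalue among sets of given volume in $\Rn$, when $n$ is large. It is likewise the unique maximizer at the index where any fixed degree of spherical harmonics first appears, and is a maximizer at no other index of polynomial size.
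\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection*{Motivation}
Write $0=\mu_0\leq\mu_1\leq\mu_2\leq\cdots$ for the Neumann eigenvalues of the Laplacian on a bounded open set in $\Rn$. Which set of given volume maximizes $\mu_k$? The answer is one ball when $k=1$, by Szeg\H{o} \cite{S54} and Weinberger \cite{W56}, and two equal balls when $k=2$, by Bucur and Henrot \cite{BH19}. For $k\geq3$, to the best of our knowledge, no maximizer has been identified in any dimension $n\geq2$.

Both known results rest on the generalized center of mass, whose well-posedness was established by Laugesen \cite{L21}. Moving the center makes $n$ trial functions orthogonal to the constant. To bound $\mu_k$ one would need orthogonality to $k$ eigenfunctions. A fold supplies the missing parameters when $k=2$, and no sharp substitute has been found for larger $k$.

This paper shows that in high dimensions a single center is enough for certain large values of $k$. It removes the only orthogonality error that matters. The other errors cost less than Weinberger's rearrangement argument gains.

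\subsection*{Overview of results}
Theorem~\ref{th:main} proves that the ball uniquely maximizes $\mu_{n+1}$ when $n$ is large. The same holds for $\mu_{n(n+3)/2}$, and in general for the first eigenvalue of the ball having any fixed angular degree. No assumption is made on symmetry, topology or regularity. The theorem includes a stability estimate whose constant is independent of the dimension.

Corollary~\ref{cor:indices} shows that these indices, together with $k=1$, are the only ones of polynomial size in $n$ at which the ball is a maximizer. Theorem~\ref{th:growth} finds the maximal eigenvalue to leading order in intermediate ranges of $k$. For example, when $k\sim tn$ with $0\leq t\leq1$ it is asymptotic to $2^t$ times the first positive eigenvalue of the ball.

\subsection*{Methods}
Suppose a set has no more eigenvalues below the target level than the ball does. We first prove that each substantial part of the set must by itself carry nearly all of these eigenvalues. Hence the set cannot have two substantial parts that are well separated, which is to say that its volume measure is concentrated. Concentration bounds the moments of polynomials.

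Now use as trial functions all eigenfunctions of the ball up to the target level, extended in Weinberger's manner and based at the center of mass. Let $X$ be the matrix of the relevant quadratic form on these functions. The number of positive eigenvalues of $X$ is at least $\tr(2X-X^2)$. In this trace, the rearrangement gain exceeds all the errors by a factor of nearly $\sqrt n$.

\subsection*{Prior results}
The closest work is by Anoop, Bobkov and Dr\'abek \cite{ABD22}. Using Weinberger-type trial functions of higher angular degree, they proved that the ball maximizes $\mu_{n+1}$ (in our numbering) among domains with fourfold rotational symmetry in every coordinate plane. Orthogonality comes there from the symmetry.

For general domains, He, Li and Tang \cite{HLT26} recently proved that the ball maximizes the harmonic mean of $\mu_1,\dots,\mu_n$. Quadratic stability for $\mu_1$ is due to Brasco and Pratelli \cite{BP12}. The two-ball theorem was first found, for simply connected plane domains, by Girouard, Nadirashvili and Polterovich \cite{GNP09}. For $k\geq3$ there are numerical candidates in the plane \cite{AF12}, and Bucur, Martinet and Oudet \cite{BMO23} proved existence of a maximizer in a relaxed class of densities. Kr\"oger's inequality \cite{K92} bounds every $\mu_k$. For sets with the volume of the unit ball and $k$ polynomial in $n$, his bound has order $n^2$, while the maximum turns out to have order $n$.

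Bounding eigenvalues by means of separated sets is an idea of Gromov and Milman \cite{GM83} and Chung, Grigor'yan and Yau \cite{CGY96}. Controlling a polynomial by the means of its derivatives is familiar from higher order concentration inequalities; see Adamczak and Wolff \cite{AW15}. We prove the versions needed here.

\subsection*{Summary of what is new in this paper, and what lies ahead}
The new points are the exact maximizers at high index, the deduction of concentration from an eigenvalue count, and the trace inequality that replaces orthogonality.

The dimension thresholds are not computed, and the proof would give very large ones. Some restriction on the dimension is necessary. Indeed, in the plane the unit disk has $\mu_3\approx9.33$, while three equal disks of the same total area have $\mu_3\approx10.17$. The first dimension in which the ball maximizes $\mu_{n+1}$ remains unknown.

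\section{\bf Results}

Let $B$ be the unit ball in $\Rn$. A \emph{density} is a measurable function $\rho$ with compact support such that
\[
0\leq\rho\leq1,\qquad \int_\Rn\rho\,dx=|B| .
\]
Its eigenvalues are defined by
\[
\mu_k(\rho)=\inf_{\mathcal X}\ \max_{f\in\mathcal X\setminus\{0\}}\frac{\int|\nabla f|^2\rho\,dx}{\int f^2\rho\,dx},
\]
where $\mathcal X$ ranges over the $(k+1)$-dimensional spaces of locally Lipschitz functions that inject into $L^2(\rho\,dx)$. If $\Omega$ is a bounded Lipschitz open set with $|\Omega|=|B|$, then $\mu_k(1_\Omega)$ is the Neumann eigenvalue $\mu_k(\Omega)$. For rougher open sets, the min-max value over $H^1(\Omega)$ is at most $\mu_k(1_\Omega)$, so the upper bounds below apply to them too. The Fraenkel asymmetry of $\rho$ is
\[
\cA(\rho)=\inf_{z\in\Rn}\frac1{|B|}\int|\rho-1_{B+z}|\,dx .
\]

Let $d_j$ be the dimension of the space $\cH_j$ of spherical harmonics of degree $j$, and put
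\[
N_\ell=d_0+d_1+\dots+d_{\ell-1}.
\]
Thus $N_1=1$, $N_2=n+1$ and $N_3=n(n+3)/2$. When $n$ is large, $N_\ell$ is the first index at which the ball has an eigenfunction of angular degree $\ell$.

\begin{theorem}[The ball maximizes higher eigenvalues]\label{th:main}
For each $\ell\geq2$ there exist constants $n_\ell$ and $c_\ell>0$ such that if $n\geq n_\ell$ and $k=N_\ell$, then every density on $\Rn$ satisfies
\[
\mu_k(\rho)\leq\mu_k(B)-c_\ell\,\cA(\rho)^2 .
\]
In particular, balls are the only maximizers of $\mu_k$, up to sets of measure zero.
\end{theorem}

The proof is in Section~\ref{sec:main}. Taking $\ell=2$ and rescaling gives
\[
\mu_{n+1}(\Omega)\,|\Omega|^{2/n}\leq\mu_{n+1}(B)\,|B|^{2/n}
\]
for every bounded open set $\Omega\subset\Rn$, when $n\geq n_2$.

\begin{corollary}[Indices at which the ball is a maximizer]\label{cor:indices}
Fix $A>0$. If $n$ is sufficiently large and $1\leq k\leq n^A$, then the ball maximizes $\mu_k$ among bounded smooth domains of the same volume if and only if $k=N_\ell$ for some $\ell\geq1$.
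\end{corollary}

See Section~\ref{sec:indices} for the proof. Next we consider the size of
\[
M_k(n)=\sup_\rho\mu_k(\rho)
\]
between the special indices. For comparison, $\mu_1(B)=n+O(1)$.

\begin{theorem}[Growth of the maximal eigenvalue]\label{th:growth}
Let $k=k(n)\geq1$ and $n\to\infty$.

\noindent(a) [Plateaus] If $N_\ell\leq k\leq n^{\ell-\eta}$ for some fixed $\ell\geq1$ and $\eta>0$, then $M_k(n)/n\to\ell$.

\noindent(b) [First transition] If $k/n\to t\in[0,1]$, then $M_k(n)/n\to2^t$.
\end{theorem}

The proof is in Section~\ref{sec:growth}. The limit is attained asymptotically by the ball in part (a), and by a product of two balls in part (b) when $t>0$. A union of $k$ equal balls has $\mu_k=k^{2/n}\mu_1(B)\sim n$ throughout these ranges. So the pattern suggested by $k=1$ and $k=2$ fails even to leading order, once $k$ is comparable to $n$.

\section{\bf Preliminaries --- counting eigenvalues, and the ball}\label{sec:prelim}

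Throughout the proofs, $n$ is sufficiently large. Positive constants $c,C$ may depend on the fixed parameters such as $\ell,A,\eta$, but not on $n$ or $\rho$, and the notation $o(1)$ is uniform in $\rho$. The letter $\Lambda$ stands for a quantity bounded by $C(\log n)^C$. Like $C$, it may change from line to line.

Write $x=r\omega$ with $r=|x|$. Let $\sigma$ be the uniform probability measure on the unit sphere, and let $\gamma$ be the centered Gaussian probability measure with covariance $I/n$. The norm in $L^2(m)$ is $\|\cdot\|_m$, and the Hilbert--Schmidt norm of a matrix is $\|\cdot\|$. Put
\[
d\nu=\frac{\rho\,dx}{|B|},\qquad d\nu_0=\frac{1_B\,dx}{|B|}.
\]
Stirling's formula gives $|B|\sim(\pi n)^{-1/2}(2\pi e/n)^{n/2}$, and so
\begin{equation}\label{eq:gauss}
\frac{dx}{|B|}\leq C\sqrt n\,e^{n(r^2-1)/2}\,d\gamma .
\end{equation}

\subsection*{Counting eigenvalues}
For an absolutely continuous probability measure $m$ with compact support and a number $\mu>0$, consider the quadratic form
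\[
q_{m,\mu}(f)=\int\big(|\nabla f|^2-\mu f^2\big)\,dm .
\]
Let $\ind(m,\mu)$ be the largest dimension of a space of locally Lipschitz functions on which this form is negative definite. By the definition of $\mu_k$,
\[
\mu\leq\mu_k(\rho)\quad\Longrightarrow\quad\ind(\nu,\mu)\leq k .
\]

\begin{lemma}[Trace inequalities]\label{le:trace}
Suppose $\ind(m,\mu)\leq k$. Given finitely many locally Lipschitz functions $f_a$, form the matrices $Q=\big(-q_{m,\mu}(f_a,f_b)\big)$ and $\Gamma=\big(\int f_af_b\,dm\big)$. Write $S_k(\Gamma)$ for the sum of the $k$ largest eigenvalues of $\Gamma$. Then
\[
\tr Q\leq\mu S_k(\Gamma)\leq\mu\sqrt k\,\|\Gamma\|\qquad\text{and}\qquad\tr(2Q-Q^2)\leq k .
\]
\end{lemma}
\begin{proof}
The matrix $Q$ has at most $k$ positive eigenvalues, and $Q\leq\mu\Gamma$. This gives the first claim. The second holds because $2t-t^2$ is at most $1$ for $t>0$ and at most $0$ for $t\leq0$.
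\end{proof}

\subsection*{Spherical harmonics}
The following facts are standard \cite{AH12}. The spherical Laplacian acts on $\cH_j$ as $-L_j$, where $L_j=j(j+n-2)$. For fixed $j$ one has $d_j\sim n^j/j!$. If $\{Y_a\}$ is an orthonormal basis of $\cH_j$ in $L^2(\sigma)$, then
\[
\sum_aY_a(\omega)Y_a(\omega')=d_jZ_j(\omega\cdot\omega'),\qquad\sum_a|\nabla_{\!S}Y_a|^2=d_jL_j .
\]
Here $Z_j$ is the Gegenbauer polynomial with $Z_j(1)=1$. On $[-1,1]$ it satisfies $|Z_j|\leq1$ and $|Z_j'|\leq L_j/(n-1)\leq C$. The recurrence $(j+n-2)Z_{j+1}=(2j+n-2)tZ_j-jZ_{j-1}$ implies by induction that
\begin{equation}\label{eq:zonal}
|Z_j(t)|\leq C\big(|t|+n^{-1/2}\big)^j .
\end{equation}

\subsection*{The ball}
Let $\lambda_j$ be the lowest Neumann eigenvalue of $B$ with angular degree $j$. Its eigenfunctions are $g_j(r)Y(\omega)$ with $Y\in\cH_j$ and $g_j>0$ on $(0,1]$. Normalize by $g_j(1)=1$, and extend by setting $g_j(r)=1$ for $r>1$. Thus $\lambda_0=0$ and $g_0\equiv1$.

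For $j\geq1$, the Rayleigh principle with trial function $r^jY$ gives the upper bound in
\[
L_j<\lambda_j\leq j(n+2j),
\]
and the lower bound comes from the angular part of the energy. Hence $\lambda_j=jn+O(1)$. The remaining eigenfunctions of each angular degree vanish on an interior sphere, so their eigenvalues are at least $(n-2)^2/4$ by Hardy's inequality. Therefore, for fixed $\ell$ and large $n$,
\[
\mu_k(B)=\lambda_\ell\quad\Longleftrightarrow\quad N_\ell\leq k<N_{\ell+1}.
\]

For $j\geq1$, the equation $(r^{n-1}g_j')'=r^{n-1}(L_j/r^2-\lambda_j)g_j$ and the condition $g_j'(1)=0$ show that $g_j$ is increasing. On $[0,1]$, the function $g_j$ is a multiple of
\[
r^j\sum_{p\geq0}\frac{(-\lambda_jr^2/4)^p}{p!\,(j+n/2)_p}.
\]
By dominated convergence of this series,
\begin{equation}\label{eq:profile}
g_j(r)/r^j\to e^{j(1-r^2)/2}\qquad\text{in $C^2[0,1]$, as $n\to\infty$.}
\end{equation}

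Fix $\ell\geq1$ and define
\[
H(r)=g_\ell'(r)^2+\Big(\frac{L_\ell}{r^2}-\lambda_\ell\Big)g_\ell(r)^2,\qquad W(r)=|H(r)-H(1)| .
\]
The next lemma is Weinberger's rearrangement argument in degree $\ell$.

\begin{lemma}[Weinberger's deficit]\label{le:deficit}
Let $\delta=|\nu-\nu_0|$ and $D=\int W\,d\delta$. Then $\int H\,d\nu=-D$. Further, for some constant $c_0>0$,
\[
W(r)\geq c_0\min(n|r-1|,1)\ \ \text{for }r>0,\qquad W(r)\geq c_0\,n\min(|r-1|,1)\ \ \text{for }r\geq\tfrac12 .
\]
\end{lemma}
\begin{proof}
Drop the subscript $\ell$. We have
\[
H(r)-H(1)=\begin{cases}(g')^2+L(r^{-2}-1)g^2+(\lambda-L)(1-g^2),&r\leq1,\\ -L(1-r^{-2}),&r\geq1.\end{cases}
\]
This is nonnegative in $B$, where $\nu\leq\nu_0$, and nonpositive outside $B$, where $\nu\geq\nu_0$. Since $\int H\,d\nu_0=0$ and both measures have mass $1$, we get $\int H\,d\nu=-D$.

The second lower bound follows from the displayed formula and \eqref{eq:profile}. Next, $\int H\,d\nu_0=0$ implies
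\[
\lambda-L\geq L\int(r^{-2}-1)g^2\,d\nu_0\geq c .
\]
Hence for $r\leq1$ we have $W\geq g^2L(1-r)+(1-g^2)c\geq\min(L(1-r),c)$, which gives the first lower bound.
\end{proof}

\section{\bf Concentrated measures}\label{sec:conc}

Fix the scales
\[
\theta=\exp\big(-(\log n)^2\big),\qquad\kappa=\frac{\sqrt n}{\log n},\qquad s=\frac{(\log n)^7}{\sqrt n}.
\]
Note that $\theta$ is smaller than every power of $1/n$. Call a probability measure $m$ \emph{concentrated} if any two Borel sets of measure at least $\theta$ are at distance less than $s$. In that case every $1$-Lipschitz function lies within $s$ of its median, outside a set of measure $2\theta$.

The first lemma says that an eigenvalue count forces a concentrated piece to exist near any substantial set.

\begin{lemma}[Finding a concentrated piece]\label{le:piece}
Suppose $\ind(\nu,\mu)\leq k\leq n^A$ and $n/2\leq\mu\leq An$. Let $S$ be a Borel set with $\nu(S)\geq\theta$. Then there exist a concentrated probability measure $m$ with compact support, and a Lipschitz function $\chi$ vanishing outside the $s/4$-neighborhood of $S$, such that:
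\begin{enumerate}[label=(\roman*),nosep]
\item $m\leq e^{\Lambda}\,dx/|B|$;
\item $\ind(m,\mu')\leq k$ for some $\mu'=\mu-o(n)$;
\item for all bounded Lipschitz functions $f$,
\[
\|\nabla(\chi f)\|_\nu\leq\|\nabla f\|_m+\kappa\|f\|_m,\qquad\|\chi f\|_\nu\geq\|f\|_m-\theta\sup|f| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J=\lceil\log_2(k+1)\rceil\leq C\log n$ and $h=(\log n)^4/\kappa$, so that $(J+1)h\leq s/4$. Consider any Borel set $T$ with
\begin{equation}\label{eq:mass}
\nu(T)\geq\theta(\theta/2)^J\geq\exp\big(-C(\log n)^3\big).
\end{equation}
Define
\[
e_T=e^{-\kappa\dist(\cdot,T)},\quad b_T=\int e_T^2\,d\nu\geq\nu(T),\quad m_T=\frac{e_T^2\,\nu}{b_T},\quad\chi_T=\frac{(e_T-e^{-\kappa h})_+}{\sqrt{b_T}} .
\]
Then $m_T$ satisfies (i). The pair $m_T,\chi_T$ satisfies (iii), because $|\nabla e_T|\leq\kappa e_T$ and $e^{-\kappa h}\leq\theta\sqrt{b_T}$. The function $\chi_T$ vanishes outside the $h$-neighborhood of $T$, and the complement of that neighborhood has $m_T$-measure at most $\theta/2$. For (ii), observe that
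\[
b_T^{-1}\|\nabla(e_Tf)\|_\nu^2\leq\Big(1+\frac1{\log n}\Big)\|\nabla f\|_{m_T}^2+(1+\log n)\kappa^2\|f\|_{m_T}^2 .
\]
Thus $q_{\nu,\mu}(e_Tf)$ is at most a positive multiple of $q_{m_T,\mu'}(f)$, with $\mu'=\mu-o(n)$.

It remains to find such a set $T$ within the $Jh$-neighborhood of $S$ for which $m_T$ is concentrated. If $m_T$ is not concentrated, then two sets of $m_T$-measure at least $\theta$ lie at distance at least $s$. Intersect them with the $h$-neighborhood of $T$, and call the results the children of $T$. Each child has $m_T$-measure at least $\theta/2$, and hence $\nu$-measure at least $\theta\nu(T)/2$.

Start from $T=S$ and take children repeatedly. Condition \eqref{eq:mass} holds through generation $J$. If no set in generations $0,\dots,J-1$ gives a concentrated measure, then generation $J$ contains $2^J>k$ sets. Any two of them descend from siblings at distance at least $s$, so their functions $\chi_T$ have disjoint supports. By (iii) with $f=1$,
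\[
q_{\nu,\mu}(\chi_T)\leq\kappa^2-\mu(1-\theta)^2<0 .
\]
This contradicts $\ind(\nu,\mu)\leq k$.
\end{proof}

Every compactly supported probability measure $m$ has a center of mass for the weight $\min(r,1)$, by \cite[Theorem 1(a)]{L21}. That is, the origin can be chosen so that
\begin{equation}\label{eq:center}
\int\min(r,1)\,\omega\,dm=0 .
\end{equation}
Put $\zeta(r)=\min(2r,1)$.

\begin{lemma}[Shape of a concentrated measure]\label{le:shape}
Fix $\ell\geq1$ and $\eta>0$. Let $m\leq e^\Lambda\,dx/|B|$ be a concentrated probability measure with compact support that satisfies \eqref{eq:center}. Suppose $\ind(m,\mu)\leq k\leq n^{\ell-\eta}$, where $n/4\leq\mu\leq An$. Write $r_0$ for a median of $r$. Then
\begin{equation}\label{eq:thin}
m\big(|r-r_0|\geq s\big)\leq2\theta,\qquad m\big(|\xi\cdot\omega|\geq6s\big)\leq3\theta\quad\text{for each unit vector $\xi$,}
\end{equation}
and
\begin{equation}\label{eq:radius}
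1-o(1)\leq r_0^2\leq\frac{\ell n}{\mu}+o(1).
\end{equation}
\end{lemma}
\begin{proof}
The first estimate in \eqref{eq:thin} holds because $r$ is $1$-Lipschitz. The function $\min(r,1)\,\xi\cdot\omega$ is $1$-Lipschitz, is bounded by $1$, and has mean zero. Its median therefore has absolute value at most $s+4\theta\leq2s$. Since $m(r\leq1/2)\leq e^\Lambda2^{-n}\leq\theta$, the second estimate follows.

The density bound gives $e^\Lambda r_0^n\geq1/2$, which is the lower bound in \eqref{eq:radius}. For the upper bound, apply Lemma~\ref{le:trace} to $f_a=d_\ell^{-1/2}\zeta(r)Y_a(\omega)$, where $\{Y_a\}$ is an orthonormal basis of $\cH_\ell$. The sum $\sum|\nabla f_a|^2$ equals $L_\ell/r^2$ for $r>1/2$ and is at most $Cn$ everywhere. Hence
\[
\tr Q\geq\mu-\frac{L_\ell}{(r_0-s)^2}-Cn\theta .
\]
On the other hand, \eqref{eq:zonal} and \eqref{eq:thin} show
\[
\|\Gamma\|^2\leq\iint Z_\ell(\omega\cdot\omega')^2\,dm\,dm\leq Cs^{2\ell}+3\theta\leq\Lambda n^{-\ell}.
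\]
Thus $\tr Q\leq\mu\Lambda n^{-\eta/2}=o(n)$, and \eqref{eq:radius} follows.
\end{proof}

When the two bounds in \eqref{eq:radius} agree, the measure is close enough to that of the ball to reproduce most of its eigenvalues.

\begin{lemma}[A piece carries nearly all the eigenvalues]\label{le:full}
In Lemma~\ref{le:shape}, assume also that $\ell\geq2$ and $\mu\geq\ell n-o(n)$. Then $\cH_{\ell-1}$ has a subspace of dimension $(1-o(1))d_{\ell-1}$ on which the functions $f=\zeta(r)Y(\omega)$ satisfy
\[
\|f\|_m\geq(1-o(1))\|Y\|_\sigma,\qquad\|\nabla f\|_m^2\leq(\ell-1+o(1))\,n\,\|Y\|_\sigma^2 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:radius}, $r_0=1+o(1)$. Let $\hat m$ be $m$ conditioned on the shell $|r-r_0|<s$. Then $\hat m\leq e^{o(n)}\gamma$ by \eqref{eq:gauss}. Talagrand's inequality \cite{T96} says that the squared quadratic transport distance from $\hat m$ to $\gamma$ is at most $2/n$ times the relative entropy of $\hat m$ with respect to $\gamma$. So there are random vectors $x$ and $y$, with laws $\hat m$ and $\gamma$, such that $\E|x-y|^2=o(1)$. The direction $\omega'$ of $y$ has law $\sigma$, and $|\omega-\omega'|\leq2|x-y|/|x|$. Hence $\E|\omega-\omega'|^2\leq\beta$ for some positive $\beta=o(1)$.

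Put $j=\ell-1$. For $Y\in\cH_j$, let $P=r^jY$ be the associated harmonic polynomial. For an orthonormal basis we have
\[
\sum_a\nabla P_a(\omega)\cdot\nabla P_a(\omega')=j(n+2j-2)\,d_j\,Z_{j-1}(\omega\cdot\omega').
\]
Indeed, the left side is rotation invariant and belongs to $\cH_{j-1}$ in each variable, and on the diagonal it equals $(L_j+j^2)d_j$. Since $1-Z_i(\omega\cdot\omega')\leq C|\omega-\omega'|^2$ for $i=j-1,j$, the nonnegative quadratic form
\[
Y\mapsto\E|Y(\omega)-Y(\omega')|^2+\frac1n\,\E|\nabla P(\omega)-\nabla P(\omega')|^2
\]
has trace at most $C\beta d_j$. It is therefore bounded by $\sqrt\beta\,\|Y\|_\sigma^2$ on a subspace of codimension at most $C\sqrt\beta\,d_j$. On that subspace, the triangle inequality yields
\[
\|Y\|_{\hat m}\geq(1-o(1))\|Y\|_\sigma,\qquad\E|\nabla P(\omega)|^2\leq(j+o(1))\,n\,\|Y\|_\sigma^2 .
\]
In the shell, $f=Y$ and $|\nabla f|\leq|\nabla P(\omega)|/(r_0-s)$. The complement of the shell has measure at most $2\theta$, and $|\nabla f|^2\leq Cnd_j\|Y\|_\sigma^2$ there. The lemma follows.
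\end{proof}

\section{\bf Proof of Theorem~\ref{th:main} --- the ball maximizes higher eigenvalues}\label{sec:main}

Let $k=N_\ell$, so that $k\sim d_{\ell-1}$ and $\mu_k(B)=\lambda_\ell$. Put
\[
\e=\big(\lambda_\ell-\mu_k(\rho)\big)_+,\qquad\mu=\lambda_\ell-\e .
\]
Since $\cA(\rho)\leq2$, we may assume $\e\leq1$. Then $\mu=\ell n+O(1)$ and $\ind(\nu,\mu)\leq k$. Place the origin at the center of mass, so that $\nu$ satisfies \eqref{eq:center}. Our goal is to prove that the deficit in Lemma~\ref{le:deficit} satisfies $D\leq2\e$.

\subsection*{Step 1 --- The whole measure is concentrated}
Suppose not. Then two sets of $\nu$-measure at least $\theta$ lie at distance at least $s$. Apply Lemma~\ref{le:piece} to each of them, getting two concentrated measures and two cutoff functions $\chi$ with disjoint supports.

Apply Lemma~\ref{le:full} to each measure, using its own center of mass and taking $\eta=1/2$. The resulting functions $f$ have $\sup|f|\leq\sqrt{d_{\ell-1}}\,\|Y\|_\sigma$. By Lemma~\ref{le:piece}(iii),
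\[
q_{\nu,\mu}(\chi f)\leq(-1+o(1))\,n\,\|Y\|_\sigma^2 .
\]
Together the two pieces give $\ind(\nu,\mu)\geq(2-o(1))d_{\ell-1}>k$, a contradiction.

Hence $\nu$ is concentrated. Lemma~\ref{le:shape} now applies to $\nu$ itself, giving \eqref{eq:thin} with $r_0=1+o(1)$. In particular, $\nu(r>2)\leq2\theta$.

\subsection*{Step 2 --- A Poincar\'e inequality for polynomials}
In Steps 2--4, let $\E$ and $\Var$ refer to $\nu$ conditioned on $\{r\leq2\}$, and let $f$ be a polynomial of degree at most $2\ell$. Expansion in Hermite polynomials shows
\[
\sup_{r\leq2}|f|\leq n^C\|f\|_\gamma,\qquad\|\nabla^if\|_\gamma^2\leq Cn^i\|f\|_\gamma^2 ,
\]
where tensors carry the euclidean norm.

Let $M$ be a median of $f$ for the conditioned measure. The sets $\{r\leq2,\,f\geq M\}$ and $\{r\leq2,\,f\leq M\}$ both have $\nu$-measure greater than $\theta$. So every point $x$ outside a set of $\nu$-measure $2\theta$ lies within distance $s$ of both. Taylor's formula at such a point gives $|f(x)-M|\leq\sum_{i\geq1}s^i|\nabla^if(x)|$. Hence
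\begin{equation}\label{eq:poincare}
\Var f\leq C\sum_{i\geq1}s^{2i}\,\E|\nabla^if|^2+\theta^{1/2}\|f\|_\gamma^2 .
\end{equation}
Apply this inequality to each component of each $\nabla^if$, starting from the highest derivative and working down. The result is
\begin{equation}\label{eq:means}
\E f^2\leq C\sum_{i\geq0}s^{2i}\,|\E\nabla^if|^2+\theta^{1/3}\|f\|_\gamma^2 .
\end{equation}

\subsection*{Step 3 --- A first bound on the deficit}
We claim that
\begin{equation}\label{eq:Dbound}
D\leq\Lambda .
\end{equation}
Apply Lemma~\ref{le:trace} to the functions $d_\ell^{-1/2}g_\ell Y_a$, with $\{Y_a\}$ an orthonormal basis of $\cH_\ell$. By Lemma~\ref{le:deficit},
\begin{equation}\label{eq:toptrace}
\tr Q=D-\e\int g_\ell^2\,d\nu\geq D-\e .
\end{equation}
So it is enough to prove $S_k(\Gamma)\leq\Lambda/n$.

Choose the basis to diagonalize $\Gamma$, with the largest eigenvalues first. Write
\[
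f_a=d_\ell^{-1/2}r^\ell Y_a=\langle T_a,x^{\otimes\ell}\rangle ,
\]
where $T_a$ is a symmetric trace-free tensor. These tensors are mutually orthogonal, with
\[
|T_a|^2=\frac{n(n+2)\cdots(n+2\ell-2)}{\ell!\,d_\ell}\leq C .
\]
Since $g_\ell\leq Cr^\ell$ and $\nu(r>2)\leq2\theta$, we have $S_k(\Gamma)\leq C\sum_{a\leq k}\E f_a^2+2\theta$.

Consider the moments $\E x^{\otimes p}$ for $1\leq p\leq\ell$. By \eqref{eq:thin}, $|\E x|\leq Cs$. For $p\geq2$, using an independent copy $x'$ of $x$,
\[
|\E x^{\otimes p}|^2=\E(x\cdot x')^p\leq C\,\E(x\cdot x')^2\leq Cs^2 .
\]
The components of $\E\nabla^if_a$ are constant multiples of the inner products of $T_a$ with $\E x^{\otimes(\ell-i)}\otimes e_{j_1}\otimes\dots\otimes e_{j_i}$. Bessel's inequality therefore gives
\[
\sum_{a\leq k}|\E\nabla^if_a|^2\leq Cn^is^2\quad\text{for }i<\ell,\qquad\sum_{a\leq k}|\nabla^\ell f_a|^2\leq Ck .
\]
Substituting into \eqref{eq:means}, and recalling $k\leq Cn^{\ell-1}$, we find
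\[
S_k(\Gamma)\leq Cks^{2\ell}+C\sum_{i<\ell}(ns^2)^is^2+Ck\theta^{1/3}\leq\Lambda/n .
\]
This proves \eqref{eq:Dbound}.

\subsection*{Step 4 --- Moments of spherical harmonics}
Next we show
\begin{equation}\label{eq:gram}
\int Y^2\,d\nu\leq\Lambda\|Y\|_\sigma^2,\qquad Y\in\cH_p,\quad p\leq2\ell .
\end{equation}

Let $t=1+4D/c_0\leq\Lambda$. By Lemma~\ref{le:deficit}, the ball $\{r\leq1+t/n\}$ has $\nu$-measure at least $3/4$. On this ball, $\nu\leq e^\Lambda\gamma$ by \eqref{eq:gauss}. Gaussian hypercontractivity \cite[Chapter 5]{J97} says that $\|f\|_{L^u(\gamma)}\leq u^\ell\|f\|_\gamma$ for $u\geq2$, when $f$ has degree at most $2\ell$. Thus
\[
\gamma\big(|f|>e\,u^\ell\|f\|_\gamma\big)\leq e^{-u}.
\]
Choosing $u$ to be a sufficiently high power of $\log n$, we deduce that $|f|\leq\Lambda\|f\|_\gamma$ on a subset of $\{r\leq2\}$ with $\nu$-measure at least $1/2$. Hence $|\E f|\leq\Lambda\|f\|_\gamma+\sqrt{2\Var f}$, and so by \eqref{eq:poincare},
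\[
\E f^2\leq\Lambda\|f\|_\gamma^2+C\sum_{i\geq1}s^{2i}\,\E|\nabla^if|^2 .
\]
Because $ns^2\leq\Lambda$, induction on the degree gives $\E f^2\leq\Lambda\|f\|_\gamma^2$.

Take $f=r^pY$, for which $\|f\|_\gamma\leq C\|Y\|_\sigma$. This controls the integral in \eqref{eq:gram} over $1/2\leq r\leq2$. The remaining region has measure at most $3\theta$, and $Y^2\leq d_p\|Y\|_\sigma^2$ everywhere. So \eqref{eq:gram} is proved.

\subsection*{Step 5 --- Comparison with the ball}
Let $Y\in\cH_p$ with $p\leq2\ell$ and $\|Y\|_\sigma=1$. We claim
\begin{align}
\int|Y|\,d\delta&\leq C\sqrt D\,\Big(1+\int Y^2\,d\nu\Big)^{1/2}\leq\Lambda\sqrt D,\label{eq:first}\\
\int\min(|r-1|,1)\,|Y|\,d\delta&\leq\Lambda\sqrt{D/n}.\label{eq:second}
\end{align}

For \eqref{eq:first}, take $t>0$ and cover $\Rn$ by three regions. The region where $W\geq t|Y|$ contributes at most $D/t$. The region where $t|Y|\geq c_0$ contributes at most $(t/c_0)\int Y^2\,d\delta$, and $\delta\leq\nu+\nu_0$. In the remaining region, Lemma~\ref{le:deficit} forces
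\[
n|r-1|<t|Y(\omega)|/c_0<1 .
\]
Since $\delta\leq nr^{n-1}\,dr\,d\sigma$, this region contributes at most $Ct\|Y\|_\sigma^2$. Optimizing in $t$ and using \eqref{eq:gram} gives \eqref{eq:first}.

For \eqref{eq:second}, the integral over $r\geq1/2$ is bounded by Cauchy--Schwarz, Lemma~\ref{le:deficit} and \eqref{eq:gram}. The rest is negligible, because $|Y|\leq\sqrt{d_p}$ and
\[
\delta(r<1/2)\leq\min(D/c_0,2^{-n})\leq C2^{-n/2}\sqrt D .
\]

Now choose orthonormal bases $\{Y_{ja}\}$ of $\cH_j$. For $0\leq i,j\leq\ell$, define matrices
\[
Q^{ij}=\big(-q_{\nu,\mu}(g_iY_{ia},g_jY_{jb})\big)_{a,b},
\]
and define $Q_0^{ij}$ in the same way with $\nu_0$ in place of $\nu$. The latter are explicit:
\[
Q_0^{ij}=0\ \ \text{if }i\neq j,\qquad Q_0^{jj}=\beta_jI,\qquad\text{where }\ \beta_j=(\mu-\lambda_j)\int g_j^2\,d\nu_0 .
\]
Notice $\beta_j\geq cn$ for $j<\ell$, while $|\beta_\ell|\leq\e$. The key estimate is
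\begin{equation}\label{eq:blocks}
\|Q^{ij}-Q_0^{ij}\|^2\leq\Lambda D\,n^{1+(i+j)/2}.
\end{equation}

To prove it, write $\Pi_p$ for projection onto $\cH_p$, and use the identity
\[
2\,\nabla_{\!S}Y_{ia}\cdot\nabla_{\!S}Y_{jb}=(L_i+L_j+\Delta_S)(Y_{ia}Y_{jb}).
\]
This shows the $(a,b)$-entry of $Q^{ij}-Q_0^{ij}$ equals
\[
\sum_{p=|i-j|}^{i+j}\int w_p(r)\,\Pi_p(Y_{ia}Y_{jb})\,d(\nu-\nu_0),\qquad w_p=\mu g_ig_j-g_i'g_j'-\frac{L_i+L_j-L_p}{2r^2}\,g_ig_j .
\]
The last term of $w_p$ vanishes if $i$ or $j$ is zero. By \eqref{eq:profile} and the Neumann condition,
\[
|w_p(r)|\leq Cn,\qquad|w_p(r)-w_p(1)|\leq Cn\min(|r-1|,1).
\]
Let $U_p\in\cH_p$ represent the linear functional $Y\mapsto\int w_pY\,d(\nu-\nu_0)$ on $\cH_p$. By \eqref{eq:first},
\[
\|U_p\|_\sigma^2\leq\Lambda n^2D .
\]
For $p=0$ and $p=1$ one can do better. When $p=0$ we may subtract the constant $w_0(1)$ from $w_0$, since $\nu$ and $\nu_0$ have equal mass. When $p=1$ we may subtract $w_1(1)\min(r,1)$ from $w_1$, \emph{by the center of mass condition} \eqref{eq:center}. In both cases \eqref{eq:second} applies, giving
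\[
\|U_p\|_\sigma^2\leq\Lambda nD,\qquad p=0,1 .
\]

The quadratic form $U\mapsto\sum_{a,b}\big(\int UY_{ia}Y_{jb}\,d\sigma\big)^2$ on $\cH_p$ is rotation invariant. By irreducibility it equals $c_{ijp}\|U\|_\sigma^2$ for some number $c_{ijp}$. Taking the trace, and using \eqref{eq:zonal} together with $\iint|\omega\cdot\omega'|^u\,d\sigma\,d\sigma\leq C_un^{-u/2}$, we obtain
\[
c_{ijp}=d_id_j\iint(Z_iZ_jZ_p)(\omega\cdot\omega')\,d\sigma\,d\sigma\leq Cn^{(i+j-p)/2}.
\]
Therefore
\[
\|Q^{ij}-Q_0^{ij}\|^2\leq C\sum_pn^{(i+j-p)/2}\,\|U_p\|_\sigma^2\leq\Lambda D\,n^{1+(i+j)/2},
\]
which is \eqref{eq:blocks}.

\subsection*{Step 6 --- The trace inequality}
Put $\tau=n^{\ell-3/2}$. Take as trial functions
\[
\beta_j^{-1/2}g_jY_{ja}\quad(j<\ell)\qquad\text{and}\qquad(\tau/d_\ell)^{1/2}g_\ell Y_{\ell a}.
\]
The first group contains exactly $k=N_\ell$ functions. The matrix of $-q_{\nu,\mu}$ on the two groups has block form
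\[
X=\begin{pmatrix}I+X_1&X_2\\X_2^{\mathsf T}&X_3\end{pmatrix}.
\]
Lemma~\ref{le:trace} says $\tr(2X-X^2)\leq k$. After expanding and cancelling $k$, this becomes
\begin{equation}\label{eq:final}
2\tr X_3\leq\|X_1\|^2+2\|X_2\|^2+\|X_3\|^2 .
\end{equation}
On the left, $\tr X_3\geq\tau(D-\e)$ by \eqref{eq:toptrace}. On the right, \eqref{eq:blocks} gives
\begin{align*}
\|X_1\|^2&\leq n^{-2}\cdot\Lambda Dn^{\ell}=\Lambda n^{-1/2}\,\tau D,\\
\|X_2\|^2&\leq\frac{\tau}{nd_\ell}\cdot\Lambda Dn^{\ell+1/2}\leq\Lambda n^{-1/2}\,\tau D,\\
\|X_3\|^2&\leq\frac{2\tau^2}{d_\ell^2}\big(d_\ell\,\e^2+\Lambda Dn^{\ell+1}\big)\leq Cn^{-3/2}\,\tau\e+\Lambda n^{-1/2}\,\tau D .
\end{align*}
Dividing \eqref{eq:final} by $\tau$ shows
\[
2(D-\e)\leq\Lambda n^{-1/2}D+Cn^{-3/2}\e .
\]
Hence $D\leq2\e$ for large $n$, as desired.

Finally, the first inequality in \eqref{eq:first} with $Y=1$ gives
\[
\cA(\rho)^2\leq\delta(\Rn)^2\leq CD\leq C\e .
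\]
If $\e>0$, then $\e=\mu_k(B)-\mu_k(\rho)$ and the theorem follows. If $\e=0$, then $\delta=0$, so that $\rho=1_B$ almost everywhere and the theorem holds with equality. \qed

\section{\bf Proof of Corollary~\ref{cor:indices} --- the other indices}\label{sec:indices}

Only finitely many degrees $\ell$ are relevant when $k\leq n^A$. The ball maximizes $\mu_{N_\ell}$, by Weinberger's theorem \cite{W56} when $\ell=1$ and by Theorem~\ref{th:main} when $\ell\geq2$.

Suppose $N_\ell<k<N_{\ell+1}$. Let $\psi$ be a smooth probability density on the sphere, and consider the domains
\[
\Omega_t=\{r<1+t(\psi(\omega)-1)\},
\]
whose volume is $|B|+O(t^2)$. By Hadamard's formula for a multiple eigenvalue \cite{H05}, the $d_\ell$ eigenvalues issuing from $\lambda_\ell$ have right derivatives at $t=0$. These derivatives are, up to a common positive factor, the eigenvalues on $\cH_\ell$ of the form
\[
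\int(\psi-1)\big(|\nabla_{\!S}Y|^2-\lambda_\ell Y^2\big)\,d\sigma=\int\psi\big(|\nabla_{\!S}Y|^2-\lambda_\ell Y^2\big)\,d\sigma+(\lambda_\ell-L_\ell)\|Y\|_\sigma^2 .
\]
Let $\psi$ approach a point mass at $\omega_0$. The limiting form is positive definite on the hyperplane $\{Y:Y(\omega_0)=0\}$, since $\lambda_\ell>L_\ell$. Thus for some smooth $\psi$, all the derivatives except possibly the smallest are positive. Because $k>N_\ell$, we conclude that $\mu_k(\Omega_t)|\Omega_t|^{2/n}>\mu_k(B)|B|^{2/n}$ for small $t>0$. \qed

\section{\bf Proof of Theorem~\ref{th:growth} --- growth of the maximal eigenvalue}\label{sec:growth}

\subsection*{Part (a) --- Plateaus}
The ball gives $M_k(n)\geq\lambda_\ell=\ell n+O(1)$. For the upper bound, fix $\alpha>\ell$ and suppose $\mu_k(\rho)\geq\alpha n$. Apply Lemma~\ref{le:piece} with $\mu=\alpha n$ and $S=\Rn$, and then apply Lemma~\ref{le:shape} to the resulting measure. Inequality \eqref{eq:radius} gives $1\leq\ell/\alpha+o(1)$, which is false for large $n$.

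\subsection*{Part (b) --- Lower bound}
If $t=0$, use the ball. Otherwise let $p=\min(k-1,n-2)$. Given $\mu>0$, take the product of a $p$-dimensional ball of radius $\sqrt{2p/\mu}$ and an $(n-p)$-dimensional ball of radius $\sqrt{(n-p-1)/\mu}$.

By Section~\ref{sec:prelim}, the first factor has at most $p+1$ eigenvalues below $\mu$. The second factor has no positive eigenvalue below $\mu$. So the product has $\mu_k\geq\mu_{p+1}\geq\mu$. Stirling's formula shows its volume is
\[
(2\pi e/\mu)^{n/2}\,2^{p/2}\,e^{O(\log n)} .
\]
Choosing $\mu$ to make this volume equal $|B|$ gives $\mu=(2^t+o(1))n$.

\subsection*{Part (b) --- Upper bound}
Fix $\alpha>1$, and suppose that for arbitrarily large $n$ some density has $\mu_k(\rho)\geq\mu=\alpha n$. We must show $\alpha\leq2^t$.

Take $m$ and $\mu'$ from Lemma~\ref{le:piece} with $S=\Rn$, and place the origin so that \eqref{eq:center} holds. By Lemma~\ref{le:shape} with $\ell=2$, the radius $R=r_0+s$ is bounded. The map $y=\min(r,R)\,\omega$ is $1$-Lipschitz. Rotate coordinates so that the matrix $\Sigma=\int yy^{\mathsf T}\,dm$ is diagonal, with entries $v_1\geq\dots\geq v_n$. The trial functions $y_1,\dots,y_{k+1}$ show that
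\begin{equation}\label{eq:linear}
v_j\leq1/\mu'\qquad\text{whenever }k<j\leq n .
\end{equation}

To bound the other entries, let
\[
d=\lceil n^{3/4}\rceil,\qquad z=(y_1,\dots,y_d),\qquad a^2=\int|z|^4\,dm .
\]
Apply Lemma~\ref{le:trace} to the $d^2$ functions $y_iy_j$ with $i,j\leq d$. Their squares sum to $|z|^4$, and their squared gradients sum to at most $(2d+2)|z|^2$. By \eqref{eq:thin},
\[
\|\Gamma\|^2=\iint(z\cdot z')^4\,dm\,dm\leq Cs^4a^2+C\theta .
\]
Hence
\[
\mu'a^2-(2d+2)a\leq C\mu'\sqrt k\,\big(s^2a+\sqrt\theta\big).
\]
Since $\sqrt k\,s^2\leq\Lambda n^{-1/2}=o(d/n)$, we obtain
\[
v_1+\dots+v_d\leq a\leq(2+o(1))\,d/\mu .
\]
In particular, $v_j\leq(2+o(1))/\mu$ for all $j\geq d$. Combining these bounds with \eqref{eq:linear} and the arithmetic--geometric mean inequality yields
\[
\det\Sigma\leq2^k\mu^{-n}e^{o(n)} .
\]

Now condition $m$ on $\{r\leq R\}$, where $y=x$. The conditioned measure has covariance at most $(1-2\theta)^{-1}\Sigma$. Its differential entropy is at least $\log|B|-\Lambda$, by Lemma~\ref{le:piece}(i). Gaussians maximize entropy for given covariance, and so
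\[
\frac n2\log\frac{2\pi e}{n}-o(n)\leq\frac n2\log\frac{2\pi e}{\mu}+\frac k2\log2+o(n).
\]
Dividing by $n/2$ and letting $n\to\infty$ gives $\alpha\leq2^t$, which completes the proof. \qed

\end{document}
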